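\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}
\newtheorem{constr}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\CGS}{\mathbf{C}_{GS}}
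\newcommand{\op}{\mathrm{op}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Del}{Del}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\gr}{gr}

\title{The curvature problem for dg algebras and prestacks over an arbitrary Artin base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hochschild complex of a dg algebra, and more generally the Gerstenhaber-Schack complex of a prestack of stable categories, can have Maurer-Cartan elements which come from no deformation in the usual sense. We solve this curvature problem over every Artin local base $R$, by taking deformations to be linear over the Auslander resolution of $R$. We prove that presentable categories over such resolutions satisfy Milnor patching, with no boundedness or generation hypothesis, and deduce that the space of deformations is the full Maurer-Cartan space. In characteristic zero, the deformation attached to a curved dg algebra is its filtered derived category.
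\end{abstract}

\maketitle

\section{Introduction}

Since the work of Gerstenhaber, one expects the deformations of an algebraic object to be the solutions of a Maurer-Cartan equation, taken up to gauge equivalence. For an algebra, the equation lives in the Hochschild complex. For presheaves of algebras, and thus for schemes, the relevant complex is due to Gerstenhaber and Schack \cite{GS}, and it was extended to prestacks in \cite{DL}. Dinh Van, Hermans and Lowen \cite{DHL} gave this complex an explicit $L_\infty$-structure (see also \cite{box}, \cite{CH}). Their paper ends by announcing an isomorphism
\begin{equation}\label{eqgoal}
\Def_{\A} \cong \underline{\MC}_{s\CGS(\A)}
\end{equation}
of functors on Artin local rings, for every prestack $\A$ of linear categories.

Noncommutative algebraic geometry needs \eqref{eqgoal} for dg algebras, for their derived categories, and for prestacks of such categories. In that setting it is false, even for a single category. A Maurer-Cartan element for a dg algebra $A$ has a component $c$ without inputs, the curvature, and the deformed differential satisfies $d^2=[c,-]$. Keller and Lowen \cite{KL} observed that for $A=k[u,u^{-1}]$ with $u$ of degree $2$, the Hochschild class $u$ comes from no deformation of any dg category Morita equivalent to $A$. Moreover, the usual candidates for a derived category of the curved algebra vanish \cite{KLN}. To say what the Maurer-Cartan equation does classify is known as the \emph{curvature problem} \cite{LVdB}. There are answers under boundedness or t-structure hypotheses \cite{DAGX}, \cite{BKP}, \cite{Iwanari}, and for torsion categories over $k[[t]]$ \cite{LVdB}. For a general category, Lurie \cite{DAGX} showed that the space of deformations maps to the Maurer-Cartan space with discrete fibres; see \cite{Chen} for related results on monoidal categories.

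The closest earlier work is that of Lehmann and Lowen. In \cite{LL1} they attach to a curved deformation over $k[t]/t^{n+1}$ a filtered derived category, glued from $n+1$ copies of $D(A)$. In \cite{LL2}, following \cite{Lehmann}, they classify first order deformations of this shape by the second Hochschild cohomology group. As far as we know, no classification of this kind was available beyond the dual numbers.

In this paper we establish \eqref{eqgoal} to all orders, over all Artin bases, and for arbitrary prestacks of presentable stable categories. Let $(R,\m)$ be an Artin local $k$-algebra with residue field $k$ and $\m^{n+1}=0$. Let $\D_R$ be the derived category of its Auslander algebra, which is the categorical resolution of $\operatorname{Spec}R$ constructed by Kuznetsov and Lunts \cite{KuLu}. It carries a symmetric monoidal structure (see \S\ref{paraus}). We define a deformation of a $k$-linear category $C$ to be a $\D_R$-linear category $\C$ together with an equivalence
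$$\D_k\otimes_{\D_R}\C\simeq \D_k\otimes C.$$
This is the usual definition, with $D(R)$ replaced by its resolution. The example above shows that the usual definition cannot be kept.

The key result, proved in \S\ref{parpatch}, is that the $\infty$-categories $\Cat(R)$ of $\D_R$-linear categories satisfy Milnor patching:
$$\Cat(R_1\times_{R_{12}}R_2)\simeq \Cat(R_1)\times_{\Cat(R_{12})}\Cat(R_2)$$
(see Theorem \ref{thmpatch}). In \S\ref{pardef} we deduce that the deformations of any prestack have a complete obstruction theory in Gerstenhaber-Schack cohomology. We then prove, over any field, that
$$\Def_C(R)\simeq \Map_{E_2}(\mathfrak D^2R,\CC(C)).$$
The right hand side is Lurie's characteristic-free form of the Maurer-Cartan space of the Hochschild complex. In characteristic zero, we obtain \eqref{eqgoal} for all prestacks, as an equivalence of spaces (see Theorem \ref{maintheorem}). Compact generation, smoothness and properness pass from a category to each of its deformations (see Theorem \ref{thmshape}).

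In \S\ref{parcurved} we make the equivalence explicit for a cofibrant dg algebra $A$ in characteristic zero. Every deformation of $D(A)$ is the filtered derived category of a curved deformation of $A$, and two curved deformations give equivalent deformations of $D(A)$ if and only if they are gauge equivalent (see Theorem \ref{thmcurved}). Here the dg Lie algebra is the classical one, with the Gerstenhaber bracket. For a general prestack our $L_\infty$-structure is obtained abstractly, and we do not compare it with the formulas of \cite{DHL}.

\medskip
\noindent\emph{Conventions.} We fix a field $k$ and grade cohomologically. We use $\infty$-categories as in \cite{HA}, and work in a universe in which all spaces below are small. Outside \S\ref{parcurved}, tensor products, quotients and $\Hom$-complexes are derived. If $\D$ is a presentably symmetric monoidal stable $\infty$-category, a \emph{$\D$-linear category} is a $\D$-module in presentable $\infty$-categories, and linear functors preserve colimits. For an $E_\infty$-algebra $B$, we write $\Cat_B$ for the $\infty$-category of $D(B)$-linear categories.

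\section{The Auslander resolution as a base}\label{paraus}

In this section we describe $\D_R$ as a category of filtered modules in which all weights above $n$ have been set to zero. Every $\D_R$-linear category then has a finite weight filtration, and all later proofs are inductions along it.

\subsection{The category $\V$}

A filtered complex is a diagram $V^0\leftarrow V^1\leftarrow\cdots$ in $D(k)$. Let $k(i)$ be the filtered complex with $k(i)^j=k$ for $j\leq i$ and $k(i)^j=0$ for $j>i$. Then $\Hom(k(i),V)=V^i$. For the Day convolution product we have $k(i)\otimes k(j)=k(i+j)$, and the unit is $k=k(0)$.

Fix $n\geq1$. Let $\V=\V_n$ be the quotient of the category of filtered complexes by the localising ideal generated by $k(n+1)$. We identify $\V$ with the category of filtered complexes such that $V^j=0$ for $j>n$. The quotient functor $V\mapsto (V^j/V^{n+1})_{j\le n}$ is symmetric monoidal. Thus in $\V$ we have $k(i)=0$ for $i>n$, and for $i,j\le n$ the object $V(i):=V\otimes k(i)$ is given by
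\begin{equation}\label{eqshift}
V(i)^j=V^{\max(j-i,0)}/V^{n+1-i}.
\end{equation}
Put $\gr^jV=V^j/V^{j+1}$. These functors are jointly conservative, and $\gr^j(V\otimes W)=\bigoplus_{a+b=j}\gr^aV\otimes\gr^bW$ for $j\leq n$. We say that $V$ has \emph{weight $\geq j$} if $\gr^iV=0$ for $i<j$. Equivalently, $V$ lies in the localising subcategory generated by the $k(i)$ with $i\geq j$.

For $j\leq n$ we denote by $V\to V_{\leq j}$ the localisation of $\V$ onto $\V_j\subseteq \V$. It is compatible with the tensor product, so it takes algebras to algebras and modules to modules. The fibre of $V_{\leq j}\to V_{\leq j-1}$ is $(\gr^jV)(j)$.

\subsection{The categories $\D_R$}

\begin{mydef}
A \emph{thickening} is a commutative algebra $R$ in $\V$ for which $k\to\gr^0R$ is an equivalence. We put $\D_R=\Mod_R(\V)$, and write $|R|$ for the $E_\infty$-algebra $R^0$. We call $R$ \emph{Artin} if every $\gr^jR$ has finite dimensional total cohomology, concentrated in degrees $\leq0$.
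\end{mydef}

Thickenings are closed under pullbacks and pushouts, and $k$ is both initial and terminal among them. We write $\m$ for the fibre of $R\to R_{\leq0}=k$. It has weight $\geq1$, so $\m^{\otimes(n+1)}=0$. Hence reduced bar constructions over $R$ are finite, and Artin thickenings are closed under pushouts.

\begin{ex}\label{exaus}
Let $(R,\m)$ be an Artin local $k$-algebra with residue field $k$ and $\m^{n+1}=0$. Setting $R^j=\m^j$ makes it an Artin thickening with $|R|=R$. The category $\D_R$ has compact generators $R(0),\dots,R(n)$, and by \eqref{eqshift}
$$\Hom(R(j),R(i))=\m^{\max(j-i,0)}/\m^{n+1-i}.$$
So $\D_R$ is the derived category of the Auslander algebra of \cite{KuLu}. Note that $\D_k=\V$.
\end{ex}

\begin{lemma}\label{lemtower}
For $1\leq j\leq n$ there is an equivalence, natural in the thickening $R$,
\begin{equation}\label{eqtower}
R_{\leq j}\simeq R_{\leq j-1}\times_{k\oplus(\gr^jR)(j)[1]}k,
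\end{equation}
where $k\oplus(\gr^jR)(j)[1]$ is the trivial square zero extension.
\end{lemma}
\begin{proof}
The inclusion $\V_j\subseteq\V$ is lax monoidal and preserves the unit and limits. It therefore preserves trivial square zero extensions, and we may assume $j=n$. Put $I=(\gr^nR)(n)$ and $Q=k\otimes_RR_{\leq n-1}$. The fibre of $k\to Q$ is $k\otimes_RI$. This equals $I$, because $\m\otimes_RI$ has weight $\geq n+1$. Hence $R=R_{\leq n-1}\times_Qk$, and the augmentation ideal of $Q$ is $I[1]$. On objects of weight $\geq n$, the monad $\bigoplus_{r\geq1}\operatorname{Sym}^r$ of nonunital commutative algebras is the identity. So $Q$ is naturally equivalent to $k\oplus I[1]$.
\end{proof}

In particular, if $R$ is Artin, then $|R|$ is an Artin $E_\infty$-algebra (a small algebra in the terminology of \cite{DAGX}).

\subsection{The categories $\Cat(R)$}

Let $\Cat(R)$ be the $\infty$-category of $\D_R$-linear categories. For a morphism of thickenings $f:R\to S$ and $\C\in\Cat(R)$, the base change $\C_S=\D_S\otimes_{\D_R}\C$ is the category of $S$-modules in $\C$ \cite[Thm.~4.8.4.6]{HA}. The right adjoint $f_*$ of $f^*:\C\to\C_S$ is the forgetful functor. It is conservative and $\D_R$-linear, and $f_*f^*=S\otimes_R-$.

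\begin{mydef}
Let $\C_{\geq j}\subseteq\C$ be the localising subcategory generated by the objects $k(i)\otimes X$ with $i\geq j$ and $X\in\C$. Its objects are said to have \emph{weight $\geq j$}. A natural transformation \emph{raises the weight} if, for all $j$, its fibre at any object of weight $\geq j$ has weight $\geq j+1$.
\end{mydef}

We have $\C_{\geq0}=\C$ and $\C_{\geq n+1}=0$, and $\V$-linear functors respect these filtrations.

\begin{lemma}\label{lemweight}
Let $f:R\to S$ be a morphism of thickenings and let $\C\in\Cat(R)$.
\begin{enumerate}
\item An object $Y\in\C_S$ has weight $\geq j$ if and only if $f_*Y$ has weight $\geq j$.
\item The unit $\id\to f_*f^*$ and the counit $f^*f_*\to\id$ raise the weight.
\item The functor $f^*$ is conservative.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Both $f^*$ and $f_*$ are $\V$-linear, and $Y$ is the colimit of its bar resolution $(f^*f_*)^{\bullet+1}Y$.

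(2) The fibre of the unit at $X$ is $J\otimes_RX$, where $J=\fib(R\to S)$. We have $\gr^0J=0$, so $J\in(\D_R)_{\geq1}$ by (1) applied to $k\to R$. This settles the unit. After applying $f_*$, the counit at $Y$ is a left inverse of the unit at $f_*Y$, so its fibre is the cofibre of that unit. We conclude by (1).

(3) If $f^*X=0$, then $X$ has weight $\geq j$ for every $j$, by (2) and induction.
\end{proof}

We will twice use the following form of the Barr-Beck theorem.

\begin{lemma}\label{lemBB}
Let $\C\in\Cat(R)$ and $\E\in\Cat(S)$, and let $p:\C\to\E$ be $\D_R$-linear. Suppose that the right adjoint $q$ of $p$ is conservative and preserves colimits, and that the canonical map $S\otimes_RY\to qpY$ is an equivalence for $Y$ in a set of generators of $\C$. Then $\C_S\to\E$ is an equivalence.
\end{lemma}
\begin{proof}
The right adjoint $q'$ of $\C_S\to\E$ satisfies $f_*q'=q$, so it is conservative and preserves colimits. By assumption the unit is an equivalence on the generators $f^*Y$, hence on all of $\C_S$. A fully faithful functor with a conservative right adjoint is an equivalence.
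\end{proof}

\section{Patching}\label{parpatch}

Throughout this section we fix morphisms of thickenings $f_1:R_1\to R_{12}$ and $f_2:R_2\to R_{12}$, and put $R=R_1\times_{R_{12}}R_2$. No finiteness, connectivity or surjectivity is assumed. Our aim is the following.

\begin{theorem}\label{thmpatch}
Base change defines an equivalence of $\infty$-categories
$$\Cat(R)\longrightarrow\Cat(R_1)\times_{\Cat(R_{12})}\Cat(R_2).$$
\end{theorem}

An object of the target is a \emph{triple} $(\C_1,\C_2,\C_{12})$, in which $\C_{12}$ is identified with the base change of both $\C_1$ and $\C_2$. The functor in the theorem has a right adjoint, which sends a triple to $\C_1\times_{\C_{12}}\C_2$. We treat the unit in \S\ref{parunit} and the counit in \S\ref{parcounit}.

\subsection{The functor $\C\longrightarrow\C_{R_1}\times_{\C_{R_{12}}}\C_{R_2}$}\label{parunit}

\begin{lemma}\label{lemunit}
This functor is an equivalence for every $\C\in\Cat(R)$.
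\end{lemma}
\begin{proof}
Its right adjoint sends $(X_1,X_2,X_{12})$ to the fibre product $X_1\times_{X_{12}}X_2$ of the underlying objects of $\C$. The unit is an equivalence because $R=R_1\times_{R_{12}}R_2$. It remains to see that the right adjoint is conservative.

Suppose that $X_1\times_{X_{12}}X_2=0$, and that $X_1$ and $X_2$ have weight $\geq j$. Then $X_1[-1]\simeq\fib(X_2\to X_{12})$ in $\C$. The map $X_2\to X_{12}$ is the unit for $f_2$, so $X_1$ has weight $\geq j+1$ by Lemma \ref{lemweight}. By symmetry, so has $X_2$. By induction both vanish.
\end{proof}

\subsection{The functor $\C_1\times_{\C_{12}}\C_2\longrightarrow\C_2$}\label{parcounit}

Fix a triple, put $\C=\C_1\times_{\C_{12}}\C_2$, and let $p:\C\to\C_2$ be the projection. The curvature problem arises at this point: over ordinary Artin rings, $\C$ may have too few objects to recover $\C_2$. We produce objects by a correction process which stops after $n+1$ steps. It takes place in the lax fibre product, a device we borrow from the study of excision in $K$-theory \cite{LT}.

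\begin{constr}\label{constrE}
Let $\LL$ be the category of tuples $L=(X_1,X_2,u)$ with $X_i\in\C_i$ and $u:f_1^*X_1\to f_2^*X_2$. Its $\Hom$-complexes are
\begin{equation}\label{eqlax}
\Hom(L,L')=\Hom(X_1,X_1')\times_{\Hom(f_1^*X_1,f_2^*X_2')}\Hom(X_2,X_2').
\end{equation}
Define $\pi:\LL\to\C_{12}$ by $\pi L=\cofib(u)$, so that $\C$ is the kernel of $\pi$. For $X\in\C_2$ and $Z\in\C_{12}$, put $NZ=\fib(f_2^*f_{2*}Z\to Z)$ and
\begin{align*}
\sigma X&=\big(f_{1*}f_2^*X,\ X,\ f_1^*f_{1*}f_2^*X\to f_2^*X\big),\\
\rho Z&=\big(f_{1*}NZ,\ f_{2*}Z,\ f_1^*f_{1*}NZ\to NZ\to f_2^*f_{2*}Z\big).
\end{align*}
Formula \eqref{eqlax} gives $\Hom(L,\sigma X)=\Hom(X_2,X)$ and
$$\Hom(L,\rho Z)=\fib\big(\Hom(f_2^*X_2,Z)\to\Hom(f_1^*X_1,Z)\big)=\Hom(\pi L,Z).$$
So $\sigma$ is right adjoint to $L\mapsto X_2$, and $\rho$ is right adjoint to $\pi$. We put
$$E=\fib(\id\to\rho\pi):\LL\longrightarrow\LL.$$
\end{constr}

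\begin{lemma}\label{lemq}
The right adjoint of $p$ is $q=E^{n+1}\sigma$. It preserves colimits, it is conservative, and it commutes with morphisms of triples.
\end{lemma}
\begin{proof}
The fibre of the counit $\pi\rho Z\to Z$ is $\cofib(f_1^*f_{1*}NZ\to NZ)$. By Lemma \ref{lemweight}, this counit raises the weight. For $Z=\pi L$, the triangle identity shows that $\pi EL$ is a shift of its fibre. Hence
\begin{equation}\label{eqimprove}
\pi L\text{ has weight }\geq j\quad\Longrightarrow\quad\pi EL\text{ has weight }\geq j+1.
\end{equation}
In particular $E^{n+1}$ takes values in $\C$. For $Y\in\C$ we have $\Hom(Y,\rho\pi L)=\Hom(\pi Y,\pi L)=0$, so $\Hom(Y,EL)=\Hom(Y,L)$. Thus $E^{n+1}$ is right adjoint to the inclusion $\C\subseteq\LL$, and $q$ is right adjoint to $p$.

The functors $\pi$, $\rho$ and $\sigma$, as well as the units and counits of the two adjunctions, are built by finite limits and colimits from the adjunctions $(f_i^*,f_{i*})$. So $q$ preserves colimits. A morphism of triples commutes with the $f_i^*$ and with the forgetful functors $f_{i*}$. It therefore commutes with $\sigma$ and $E$, that is, the Beck-Chevalley transformation for $q$ is an equivalence.

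Finally, let $X\in\C_2$ have weight $\geq j$. Then $\pi\sigma X$ has weight $\geq j+1$ by Lemma \ref{lemweight}, and so has every $\pi E^s\sigma X$ by \eqref{eqimprove}. The cofibre of $E^{s+1}\sigma X\to E^s\sigma X$ has second component $f_{2*}\pi E^s\sigma X$. Hence the counit $pqX\to X$ raises the weight. If $qX=0$, it follows by induction that $X=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmpatch}]
By Lemma \ref{lemunit} and symmetry, it suffices to show that $\C_{R_2}\to\C_2$ is an equivalence. By Lemmas \ref{lemBB} and \ref{lemq}, we only have to check that $\alpha_Y:R_2\otimes_RY\to qpY$ is an equivalence for every $Y=(Y_1,Y_2,Y_{12})$ in $\C$.

Tensoring with the components of $Y$ defines a morphism of triples
$$(\D_{R_1},\D_{R_2},\D_{R_{12}})\longrightarrow(\C_1,\C_2,\C_{12}).$$
By Lemma \ref{lemunit}, the fibre product of the first triple is $\D_R$, and its functor $q$ is restriction of scalars. The induced functor $\D_R\to\C$ is $-\otimes_RY$. The Beck-Chevalley transformation of this morphism, evaluated at $R_2\in\D_{R_2}$, is $\alpha_Y$. It is an equivalence by Lemma \ref{lemq}.
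\end{proof}

\begin{rem}
Base change is symmetric monoidal. So the theorem also holds for monoidal and braided categories, and for algebras in $\Cat(R)$ over any $\infty$-operad.
\end{rem}

\section{Deformations of prestacks}\label{pardef}

In this section we define the deformation functor of a prestack and compute its tangent complex (\S\ref{parGS}, \S\ref{parDef}). We identify it with the Maurer-Cartan functor in \S\ref{parcomp}, and describe the deformed categories in \S\ref{parshape}.

\subsection{The GS complex}\label{parGS}

Let $\U$ be a small category. By a \emph{prestack} we now mean a functor of $\infty$-categories $\A:\U^{\op}\to\Cat_k$. The twists are part of the coherence data of such a functor. The morphisms between two prestacks $\A$ and $\A'$ form a $k$-linear category $\Fun_k(\A,\A')$, the end of the categories $\Fun_k(\A(U),\A'(V))$ of linear functors.

\begin{mydef}
For $W\in D(k)$, put $\CGS(\A;W)=\Hom(\id_\A,W\otimes\id_\A)$, computed in $\Fun_k(\A,\A)$. The \emph{Gerstenhaber-Schack complex} is $\CGS(\A)=\CGS(\A;k)$, with cohomology $H^*_{GS}(\A)$.
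\end{mydef}

If $W$ is perfect, then $\CGS(\A;W)=\CGS(\A)\otimes W$. Writing out the end gives
$$\CGS(\A)\simeq\Tot\Big(\prod_{\sigma\in N_\bullet(\U)}\Hom(\sigma^*,\sigma^*)\Big),$$
where $\sigma^*:\A(U_p)\to\A(U_0)$ is the restriction functor along a $p$-simplex $\sigma$. If $\A(U)=D(\mathfrak a(U))$ for a prestack $\mathfrak a$ of linear categories, the factor at $\sigma$ is the Hochschild complex of $\mathfrak a(U_p)$ with coefficients in $\mathfrak a(U_0)$, as in \cite{DL}. If $\U$ is a point, then $\A$ is a single category $C$, and we obtain its Hochschild complex $\CC(C)$.

\subsection{The functor $\Def_\A$}\label{parDef}

\begin{mydef}\label{defdef}
For a thickening $R$, the space $\Def_\A(R)$ of \emph{deformations of $\A$ over $R$} is the fibre of
$$\Fun(\U^{\op},\Cat(R))^{\simeq}\longrightarrow\Fun(\U^{\op},\Cat(k))^{\simeq}$$
over $\V\otimes\A$. For an Artin $E_\infty$-algebra $B$, the space $\Def^{\cl}_\A(B)$ of \emph{classical deformations} is the fibre of $\Fun(\U^{\op},\Cat_B)^\simeq\to\Fun(\U^{\op},\Cat_k)^\simeq$ over $\A$.
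\end{mydef}

\begin{theorem}\label{thmlex}
The functor $\Def_\A$ preserves finite limits. For $V\in\V$ of weight $\geq1$ we have, naturally in $V$,
$$\Def_\A(k\oplus V)\simeq\Omega^\infty\CGS(\A;V^0[2]).$$
\end{theorem}
\begin{proof}
The space $\Def_\A(k)$ is contractible, and pullbacks are preserved by Theorem \ref{thmpatch}.

We compute $\Omega^2\Def_\A(R)$ at the trivial deformation $\D_R\otimes\A$. It is the space of automorphisms of the identity of $\D_R\otimes\A$ with a trivialisation after base change to $k$. By Lemma \ref{lemweight}(3), we may replace automorphisms by endomorphisms. The $\D_R$-linear endofunctors of $\D_R\otimes\A$ form the category $\Fun_k(\A,\D_R\otimes\A)$. In it, the identity corresponds to $e\otimes\A$, where $e:D(k)\to\D_R$ is the unit. The right adjoint $M\mapsto M^0$ of $e$ is $k$-linear, so the endomorphism complex of $e\otimes\A$ is $\CGS(\A;R^0)$. We find
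$$\Omega^2\Def_\A(R)\simeq\Omega^\infty\CGS(\A;\m^0).$$
By the first assertion, $\Def_\A(k\oplus V)\simeq\Omega^2\Def_\A(k\oplus V[2])$, which completes the proof.
\end{proof}

Combining this with Lemma \ref{lemtower}, we obtain the obstruction theory.

\begin{cor}
Let $R$ be as in Example \ref{exaus} and let $1\le j\le n$. A deformation of $\A$ over $R/\m^j$ has an obstruction class in $H^3_{GS}(\A)\otimes\m^j/\m^{j+1}$, which vanishes if and only if it lifts to $R/\m^{j+1}$. In that case, the equivalence classes of lifts form a torsor under $H^2_{GS}(\A)\otimes\m^j/\m^{j+1}$.
\end{cor}

\begin{rem}
The proofs of Theorems \ref{thmpatch} and \ref{thmlex} do not use that $k$ is a field. They apply to any $E_\infty$-ring $k$, and in particular to $2$-periodic categories.
\end{rem}

\subsection{The morphism $\Def^{\cl}_\A\longrightarrow\Def_\A$}\label{parcomp}

The symmetric monoidal functor $D(|R|)\to\D_R$ induces a map $\Def^{\cl}_\A(|R|)\to\Def_\A(R)$, natural in the Artin thickening $R$. We show that this map determines its target.

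\begin{lemma}\label{lemdiscrete}
The following maps have discrete fibres:
\begin{enumerate}
\item $\Def^{\cl}_\A(|R|)\to\Def_\A(R)$, for an Artin thickening $R$;
\item $\Def^{\cl}_\A(B)\to\Def^{\cl}_\A(B_1)\times_{\Def^{\cl}_\A(B_{12})}\Def^{\cl}_\A(B_2)$, for a pullback $B=B_1\times_{B_{12}}B_2$ of Artin $E_\infty$-algebras.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The functor $D(|R|)\to\D_R$ is fully faithful, and its right adjoint $M\mapsto M^0$ is $D(|R|)$-linear. Hence $\E\to\D_R\otimes_{D(|R|)}\E$ is fully faithful for every $\E\in\Cat_{|R|}$. On mapping spaces, base change $\Cat_{|R|}\to\Cat(R)$ is given by composition with this functor, so it is an inclusion of components. This property passes to diagram categories. It implies that the induced map on groupoid cores has discrete fibres. The same holds for $R=k$, and a fibre of the map in (1) is thus a fibre of a map between discrete spaces.

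(2) The same argument applies, since $\E\to\E_{B_1}\times_{\E_{B_{12}}}\E_{B_2}$ is fully faithful for every $\E\in\Cat_B$.
\end{proof}

Recall that a \emph{formal moduli problem} is a functor $X$ from Artin $E_\infty$-algebras to spaces with $X(k)\simeq *$, which preserves pullbacks along maps that are surjective on $H^0$. It has a tangent complex $T$, with $X(k\oplus W)\simeq\Omega^\infty(T\otimes W)$.

\begin{mydef}
A functor $H$ from Artin thickenings to spaces is a \emph{moduli functor} if $H(k)\simeq*$, if $H$ preserves the pullbacks \eqref{eqtower}, and if for $1\leq j\leq n$ there is a complex $T_j$ such that $H(k\oplus W(j))\simeq\Omega^\infty(T_j\otimes W)$ naturally in $W$.
\end{mydef}

By Theorem \ref{thmlex}, $\Def_\A$ is a moduli functor. So is $R\mapsto X(|R|)$, for every formal moduli problem $X$. We compare them by a variant of Goodwillie's approximation \cite{Goodwillie}.

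\begin{constr}
For an Artin thickening $R$, let $R^{[\bullet]}$ be the Amitsur complex of $R\to k$, so that $R^{[s]}=k^{\otimes_R(s+1)}$. Because the tensor products are taken in $\V$, these are again Artin thickenings. For a functor $G$ from Artin thickenings to spaces, we put
$$\T G(R)=\Tot G(R^{[\bullet]}).$$
There is a natural map $G\to\T G$, and $\T G(k)\simeq G(k)$.
\end{constr}

\begin{lemma}\label{lemT}
Let $H$ be a moduli functor.
\begin{enumerate}
\item The map $H\to\T H$ is an equivalence.
\item If $G(k)\simeq*$ and $G\to H$ has discrete fibres, then $\T^2G\to\T^2H\simeq H$ is an equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The fibre of the map from $R$ to the partial totalisation $\Tot_sR^{[\bullet]}$ is $\m^{\otimes_R(s+1)}$ \cite[Prop.~2.14]{MNN}. It vanishes for $s\geq n$. Partial totalisations are finite limits, so every exact functor preserves the limit $R\simeq\Tot R^{[\bullet]}$. In particular
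$$T_j\otimes\gr^jR\simeq\Tot\,(T_j\otimes\gr^jR^{[\bullet]}).$$
By \eqref{eqtower} there are fibre sequences
$$H(R_{\leq j})\to H(R_{\leq j-1})\to\Omega^\infty(T_j\otimes\gr^jR[1]),$$
natural in $R$. By induction on $j$, the map $H(R_{\leq j})\to\Tot H((R^{[\bullet]})_{\leq j})$ is an equivalence. Now take $j=n$.

(2) A fibre of $\T G(R)\to\T H(R)$ is the totalisation of a cosimplicial space $Y^\bullet$, where $Y^s$ is a fibre of $G(R^{[s]})\to H(R^{[s]})$. As $R^{[0]}=k$, the space $Y^0$ is contractible. As all $Y^s$ are discrete, $\Tot Y^\bullet$ is the equaliser of $Y^0\rightrightarrows Y^1$, so it is empty or contractible.

Now repeat the argument for $\T G\to\T H$. This time each $Y^s$ is empty or contractible, and it is not empty because it receives a map from $Y^0$. So $\Tot Y^\bullet$ is contractible.
\end{proof}

\begin{prop}\label{propcomp}
Let $X$ be a formal moduli problem and let $\Def^{\cl}_\A\to X$ be a natural transformation with discrete fibres. Then $\Def_\A(R)\simeq X(|R|)$, naturally in the Artin thickening $R$ and compatibly with the maps from $\Def^{\cl}_\A(|R|)$.
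\end{prop}
\begin{proof}
Put $G(R)=\Def^{\cl}_\A(|R|)$. By Lemmas \ref{lemdiscrete}(1) and \ref{lemT}, both sides are equivalent to $\T^2G$.
\end{proof}

In particular, whenever $\Def^{\cl}_\A$ is itself a formal moduli problem, the two notions of deformation agree. For the general case we use three results from the literature.

\begin{enumerate}
\item[(L1)] For $C\in\Cat_k$, the Hochschild complex $\CC(C)$ is an $E_2$-algebra. The functor $B\mapsto\Map_{E_2}(\mathfrak D^2B,\CC(C))$, where $\mathfrak D^2$ denotes $E_2$-Koszul duality, is a formal moduli problem. It receives a map with discrete fibres from $\Def^{\cl}_C$ \cite[\S5.3, in particular Thm.~5.3.16]{DAGX}.
\item[(L2)] In characteristic zero, a functor on Artin $E_\infty$-algebras which is contractible on $k$ and has the property of Lemma \ref{lemdiscrete}(2) admits a map with discrete fibres to a formal moduli problem \cite[Thm.~5.1.9]{DAGX}.
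\item[(L3)] In characteristic zero, a formal moduli problem with tangent complex $T$ is the Maurer-Cartan functor $\MC_\bullet(\g\otimes-)$ of a dg Lie algebra $\g$ with $\g\simeq T[-1]$ \cite[Thm.~2.0.2]{DAGX}, \cite{Pridham}.
\end{enumerate}

\begin{theorem}\label{maintheorem}
Let $R$ range over Artin thickenings, for instance Artin local $k$-algebras $(R,\m)$ with residue field $k$ and $\m^{n+1}=0$.
\begin{enumerate}
\item For every $k$-linear category $C$ there is a natural equivalence
$$\Def_C(R)\simeq\Map_{E_2}(\mathfrak D^2|R|,\CC(C)).$$
\item Let $k$ have characteristic zero. For every prestack $\A$ there is an $L_\infty$-structure on $s\CGS(\A)=\CGS(\A)[1]$, independent of $n$, and a natural equivalence
$$\Def_\A(R)\simeq\MC_\bullet(s\CGS(\A)\otimes\m^0).$$
\end{enumerate}
In both cases, the space of deformations depends only on $|R|$, and not on its filtration or on $n$.
\end{theorem}
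\begin{proof}
(1) follows from (L1) and Proposition \ref{propcomp}.

For (2), Lemma \ref{lemdiscrete}(2) and (L2) give a formal moduli problem $X$ to which Proposition \ref{propcomp} applies. By Theorem \ref{thmlex} for $V=W(1)$, its tangent complex is $\CGS(\A)[2]$. We conclude by (L3) and homotopy transfer.
\end{proof}

\subsection{The deformed categories}\label{parshape}

A compactly generated $k$-linear category is \emph{proper} if the $\Hom$-complexes between compact objects are perfect. It is \emph{smooth} if its identity functor lies in the thick subcategory generated by the functors $\Hom(X,-)\otimes Y$, with $X$ and $Y$ compact.

\begin{theorem}\label{thmshape}
Let $\C$ be a deformation of a $k$-linear category $C$ over an Artin thickening $R$. Then $\C_{\geq j}/\C_{\geq j+1}\simeq C$ for $0\leq j\leq n$. If $C$ is compactly generated, then so is $\C$. If moreover $C$ is smooth, respectively proper, over $k$, then so is $\C$.
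\end{theorem}
\begin{proof}
Write $i:R\to k$ and $C_0=\C_k=\V\otimes C$. The objects of $C_0$ are the diagrams $X^0\leftarrow\dots\leftarrow X^n$ in $C$. By Lemma \ref{lemweight}, the adjunction $(i^*,i_*)$ induces an equivalence on each quotient of the weight filtration. For $C_0$ these quotients are $C$, which proves the first claim.

Assume that $C$ is compactly generated. Then so is $C_0$, and $C_0$ is smooth or proper if $C$ is, because $\V$ is the derived category of a quiver of type $A_{n+1}$. Below, $V$ stands for a compact object of $\V$. By \eqref{eqshift}, the functor $V\otimes-$ on $C_0$ preserves limits, colimits and compact objects. We claim that:
\begin{enumerate}
\item[(a)] $\id_\C$ is a finite extension of functors $i_*(V\otimes i^*-)$;
\item[(b)] $i^*i_*$ is a finite extension of functors $V\otimes-$.
\end{enumerate}
An $R$-module $M$ with underlying object $W(j)$ is restricted from $k$, since $M\to i_*((i^*M)_{\leq j})$ is an equivalence. Hence the truncations $R_{\leq j}$ exhibit $R$ as a finite extension of modules $i_*V$. Tensoring with an object of $\C$ gives (a). For (b), put $B=k\otimes_Rk$, with inclusions $a,b:k\to B$ and multiplication $\mu:B\to k$. Then $i^*i_*\simeq a_*b^*$. Applying (a) to $\C_B$ shows that $a_*b^*$ is a finite extension of functors $a_*\mu_*(V\otimes\mu^*b^*-)\simeq V\otimes-$.

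By (a), $\Hom(X,-)$ is a finite extension of functors $\Hom(i^*X,V\otimes i^*-)$. So $X\in\C$ is compact as soon as $i^*X$ is. By (b), $i_*$ therefore preserves compact objects, and by (a) its image generates. Hence $\C$ is compactly generated. Properness follows from (b) and $\Hom(i_*X,i_*Y)=\Hom(i^*i_*X,Y)$.

By (b), $i^*$ preserves the product of any family of the form $(i_*Z_\alpha)_\alpha$. By (a), every family in $\C$ is a finite extension of such families, so $i^*$ preserves all products. It thus has a left adjoint $i_\sharp$, which preserves compact objects. If $C_0$ is smooth, then (a) places $\id_\C$ in the thick subcategory generated by the functors
$$\Hom(X,i^*-)\otimes i_*(V\otimes Y)\simeq\Hom(i_\sharp X,-)\otimes i_*(V\otimes Y)$$
with $X,Y\in C_0$ compact. So $\C$ is smooth.
\end{proof}

\section{Curved deformations}\label{parcurved}

In this section $k$ has characteristic zero. We attach a deformation of $D(A)$ to every curved deformation of a dg algebra $A$, and show directly that this identifies $\Def_{D(A)}$ with the Maurer-Cartan functor of the classical Hochschild dg Lie algebra $s\CC(A)$. We do not use (L1)--(L3).

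We assume that $A$ is cofibrant. This is harmless, since a cofibrant replacement changes neither $D(A)$ nor the quasi-isomorphism class of $s\CC(A)$ \cite{Keller}. The inclusion of the dg Lie subalgebra
$$\g=\Der(A)\oplus sA\subseteq s\CC(A)$$
is then a quasi-isomorphism, so we may work with $\g$.

\subsection{The category $\D(A_\gamma)$}

A \emph{strict thickening} is a commutative dg algebra $R=k\oplus\m$ with dg ideals $R=R^0\supseteq R^1=\m\supseteq\dots\supseteq R^{n+1}=0$ such that $R^iR^j\subseteq R^{i+j}$. A Maurer-Cartan element $\gamma=(\delta,c)$ of $\g\otimes\m$ is the same thing as a curved dg algebra $A_\gamma=(A\otimes R,d+\delta,c)$ reducing to $A$. That is,
$$(d+\delta)^2=[c,-],\qquad (d+\delta)c=0.$$
The Deligne groupoid $\Del(R)$ has these elements as objects. Its morphisms are the gauge transformations. These are the isomorphisms $(\varphi,a)$ of curved dg $R$-algebras in which $\varphi$ is the identity modulo $\m$ and $a\in(A\otimes\m)^1$.

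A \emph{filtered $A_\gamma$-module} is a graded $A\otimes R$-module $M=M^0\supseteq\dots\supseteq M^{n+1}=0$ with $R^iM^j\subseteq M^{i+j}$, together with a filtration preserving derivation $d_M$ such that $d_M^2=c$. Each $\gr^jM$ is a dg $A$-module. The filtration preserving module maps make the filtered modules into a dg category. We call $M$ \emph{finite free} if, forgetting $d_M$, it is a finite sum of shifts of the modules $A\otimes R(i)$, with $R(i)$ given by \eqref{eqshift}. The following generators are modelled on those of \cite{LL1}.

\begin{constr}
For $0\leq i\leq n$, let $G(i)$ be the finite free module on a generator $e$ of weight $i$ and degree $0$ and a generator $e'$ of weight $i+1$ and degree $1$, with
$$de=e',\qquad de'=ce.$$
This is a filtered module because $c$ has weight $\geq1$. For $i=n$ we have $e'=0$.
\end{constr}

A map $G(i)\to M$ is a pair in $M^i\times M^{i+1}$. Evaluation at $e$ gives a surjection of complexes
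\begin{equation}\label{eqcorep}
\Hom(G(i),M)\longrightarrow\gr^iM.
\end{equation}
Its kernel $M^{i+1}\times M^{i+1}$ is contractible, so \eqref{eqcorep} is a quasi-isomorphism.

Let $\PP_\gamma$ be the dg category of finite free modules lying, up to homotopy, in the thick subcategory generated by the $G(i)$. Inverting the homotopy equivalences in $Z^0\PP_\gamma$ gives its dg nerve (as in \cite[Prop.~1.3.4.5]{HA}). We define the \emph{filtered derived category} $\D(A_\gamma)$ to be the ind-completion of this stable $\infty$-category. Its compact generators $G(i)$ corepresent the functors $\gr^i$.

For $A=k$ and $\gamma=0$ we write $\PP_R$ for $\PP_\gamma$. The same subcategory is then generated by the $R(i)$, so we recover $\D_R$. For $R=k$, we recover $\V\otimes D(A)$. The tensor product over $R$, taken modulo filtration $n+1$, makes $Z^0\PP_R$ symmetric monoidal. It makes $Z^0\PP_\gamma$ a module over it, with $R(i)\otimes G(j)=G(i+j)$. These operations are exact and preserve homotopy equivalences. Hence $\D(A_\gamma)\in\Cat(R)$.

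A gauge transformation $(\varphi,a)$ transports filtered modules, by twisting the action by $\varphi$ and the differential by $a$. This does not change $\gr^i$, so by \eqref{eqcorep} it preserves the $G(i)$ up to homotopy. Extension of scalars along a morphism $f:R\to S$ of strict thickenings also preserves the $G(i)$. So $\D(A_\gamma)$ is functorial in the pair $(R,\gamma)$.

\begin{lemma}\label{lembc}
The functor $\D(A_\gamma)_S\to\D(A_{f(\gamma)})$ is an equivalence.
\end{lemma}
\begin{proof}
Extension of scalars $p$ sends the compact generators to the compact generators. So its right adjoint $q$ is conservative and preserves colimits. By Lemma \ref{lemBB}, it remains to compare $S\otimes_RY$ with $qpY$ for $Y=G(j)$.

For a strictly filtered dg $R$-module $N$, form the strict tensor product $N\otimes_RG(j)$ modulo filtration $n+1$. Its $i$th graded piece is an extension of $A\otimes\gr^{i-j-1}N[-1]$ and $A\otimes\gr^{i-j}N$. As a functor of $N$, this piece therefore preserves filtered quasi-isomorphisms and filtered colimits. For $N\in\PP_R$, it computes $\Hom(G(i),N\otimes_RY)$ by \eqref{eqcorep}. It does so for all $N$, since $N$ is resolved by a filtered colimit of objects of $\PP_R$. Taking $N=S$, we get
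$$\Hom(G(i),S\otimes_RY)\simeq\gr^i(pY)\simeq\Hom(G(i),qpY)$$
for all $i$, as required.
\end{proof}

\subsection{The morphism $\MC_\bullet\longrightarrow\Def_{D(A)}$}

By Lemma \ref{lembc} we have maps $\Del(R)\to\Def_{D(A)}(R)$, natural in $R$. Let $\Omega_s$ be the algebra of polynomial forms on the $s$-simplex, and put $R_s=k\oplus(\m\otimes\Omega_s)$. The maps $R\to R_s$ are equivalences of thickenings. The realisation of $\Del(R_\bullet)$ is the Maurer-Cartan space $\MC_\bullet(\g\otimes\m)$, because the simplicial gauge group is contractible \cite{Hinich}. We thus obtain a natural map
$$\Phi_R:\MC_\bullet(s\CC(A)\otimes\m)\simeq\MC_\bullet(\g\otimes\m)\longrightarrow\Def_{D(A)}(R),\qquad\gamma\longmapsto\D(A_\gamma).$$

\begin{theorem}\label{thmcurved}
For every finite dimensional strict thickening $R$, the map $\Phi_R$ is an equivalence. In particular, for an Artin local $k$-algebra $R$ with residue field $k$ and $\m^{n+1}=0$, the assignment $A_\gamma\mapsto\D(A_\gamma)$ is a bijection from gauge equivalence classes of curved deformations of $A$ to equivalence classes of deformations of $D(A)$ over $R$.
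\end{theorem}
\begin{proof}
\emph{Step 1: reduction to $R=k\oplus W(j)$.} Put $I=\gr^jR$. Let $R'=R_{\leq j}\oplus I[1]$ be the cone of the inclusion $I\to R_{\leq j}$, with $I[1]$ in weight $j$ and multiplying to zero with the augmentation ideal. Then $R'\to R_{\leq j-1}$ is a filtered quasi-isomorphism. The projection $R'\to k\oplus I(j)[1]$ is surjective in each filtration step, and its fibre product with $k$ is $R_{\leq j}$.

The functor $\MC_\bullet$ inverts the first map and turns the fibre product into a fibre sequence \cite{Hinich}, \cite{DR}. So does $\Def_{D(A)}$, by Theorem \ref{thmlex}. By induction on $j$, we may assume $R=k\oplus W(j)$ for a finite dimensional complex $W$. Both sides of $\Phi$ at $W$ are the loop spaces of their values at $W[1]$. It therefore suffices to show that $\Phi$ is bijective on $\pi_1$ at the trivial deformation, for every $W$.

\emph{Step 2: the fundamental groups.} On the left, $\pi_1=H^0(\g\otimes W)=\Ext^1_{A^e}(A,A\otimes W)$. The class of a cocycle $z=(\theta,a)$ is represented by the gauge automorphism $(1+\theta,a)$ of $A\otimes R$.

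On the right, a loop is an autoequivalence of $\D_R\otimes D(A)$ lifting the identity. Its value on the free module of weight zero is a filtered $A$-bimodule $N$, and $N^0$ sits in a triangle
\begin{equation}\label{eqext}
A\otimes W\longrightarrow N^0\longrightarrow A.
\end{equation}
Apply Theorem \ref{thmpatch} to $R=k\times_{k\oplus W(j)[1]}k$. It shows that every loop is patched from a natural automorphism $1+\eta$ of the identity over $k\oplus W(j)[1]$. By the proof of Theorem \ref{thmlex}, these correspond bijectively to the classes $\eta\in\Ext^1_{A^e}(A,A\otimes W)$. The patched bimodule $N^0$ is the fibre product of $A$ with itself over $A\oplus(A\otimes W[1])$, along $1$ and $1+\eta$. This is $\fib(\eta)$. So the class of \eqref{eqext} defines a bijection from $\pi_1\Def_{D(A)}(R)$ to $\Ext^1_{A^e}(A,A\otimes W)$.

For the loop $\Phi(z)$, the bimodule $N^0$ is $A\oplus(A\otimes W)$, with one action twisted by $1+\theta$ and the differential twisted by $a$. This is the standard extension attached to the Hochschild cocycle $z$, so its class is $\pm[z]$. Hence $\Phi$ is bijective on $\pi_1$.
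\end{proof}

\begin{ex}
The construction of $\D(A_\gamma)$ does not require $A$ to be cofibrant. Take $A=k[u,u^{-1}]$, $R=k[\epsilon]$, $n=1$ and $c=\epsilon u$, the example of \cite{KL}. By \eqref{eqcorep}, $\Hom(G(0),G(1))$ is acyclic, and $\Hom(G(1),G(0))$ is a shift of the cone of $u$ on $A$, which is acyclic too. So $\D(A_\gamma)\simeq D(A)\times D(A)$. For the trivial deformation, the same computation gives the cone of the zero map. Thus the curvature is recorded in the gluing of the two copies of $D(A)$.
\end{ex}

\end{document}
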